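\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lie}{\mathcal{L}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Null}{\operatorname{Null}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\VV}{\mathbb{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
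\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{$\Spin(7)$-conifolds and the Hitchin index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct metrics with holonomy $\Spin(7)$ that are conically singular at one end and asymptotically conical at the other, where the two cones have full holonomy and are not isometric. They exist on $\R\times N(k,l)$ for infinitely many Aloff--Wallach spaces, and play the role of trajectories between distinct critical points of Hitchin's functional.

We also develop the deformation theory of $\Spin(7)$-conifolds with conical singularities. We prove that the obstructions and the virtual dimension are governed by the Hitchin index, as conjectured by Solé-Farré. In our examples the index goes up by one between the two ends, and the moduli space is smooth of the predicted dimension.
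\end{abstract}
\maketitle

\section{Introduction}

A $G_2$-structure $\phi$ on a closed $7$-manifold $\Sigma$, with dual $4$-form $\psi$, is nearly parallel if $d\phi=4\psi$. Equivalently,
$$\Phi_C=r^3dr\wedge\phi+r^4\psi$$
is a torsion-free $\Spin(7)$-structure on the cone over $\Sigma$. One calls $\phi$ proper if the holonomy of the cone is all of $\Spin(7)$.

Hitchin \cite{Hit01} realised nearly parallel structures as the critical points of a functional on exact stable $4$-forms. Solé-Farré \cite{Sol24} showed that the gradient flow of this functional sweeps out $\Spin(7)$ metrics, and attached a Morse-like index to each critical point. In terms of the spaces $\cE(\lambda)=\{\beta\in\Omega^4_{27}\mid d*\beta=\lambda\beta\}$, this \emph{Hitchin index} and the corresponding nullity are
$$\Ind(\phi)=\sum_{\lambda\in(-4,0)}\dim\cE(\lambda)\;,\qquad \Null(\phi)=\dim\cE(-4)\;.$$

The outlook of \cite{Sol24} proposes a picture modelled on instanton Floer theory. A trajectory between two critical points is a conifold with one conically singular (CS) end and one asymptotically conical (AC) end. The virtual dimension of its moduli space should be the difference of the two indices. More generally, the index should count the obstructions to deforming a conical singularity. For $G_2$-conifolds the last statement is supported by the work of Karigiannis and Lotay \cite{KL20}. For $\Spin(7)$-conifolds the picture is left as a conjecture, since only the purely AC case had been treated, by Lehmann \cite{Leh24}.

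To our knowledge, no conifold of exceptional holonomy joining two different non-flat cones has appeared in the literature. Our main result provides infinitely many, on the Aloff--Wallach spaces $N(k,l)=\SU(3)/S^1_{k,l}$.

\begin{theorem*}
Let $k\neq l$ be coprime positive integers with $k/l$ sufficiently close to $1$. Let $\phi_{k,l}$ be the homogeneous nearly parallel structure on $N(k,l)$ described in Section \ref{AW}. Then $\R\times N(k,l)$ carries a $\Spin(7)$-structure $\Phi$, with holonomy equal to $\Spin(7)$, satisfying the following.
\begin{enumerate}[label=(\roman*)]
\item At $-\infty$ it has a conical singularity modelled on the cone over $\phi_{k,l}$. At $+\infty$ it is asymptotic to the cone over a proper nearly parallel structure $\phi_*$ on $N(k,l)$ (cf. Prop. \ref{exist}).
\item The automorphism group of $\phi_*$ is $5$-dimensional. The Hitchin indices are $\Ind(\phi_{k,l})=1$ and $\Ind(\phi_*)=2$ (cf. Prop. \ref{indices}).
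\item The deformations of $\Phi$ are unobstructed. Every nearby conifold with the same two cones is isomorphic to a rescaling of $\Phi$ (cf. Prop. \ref{regular}).
\end{enumerate}
\end{theorem*}

The group $H^4(N(k,l);\Z)$ has order $k^2+kl+l^2$, so infinitely many homotopy types occur. Part (iii) rests on our second result, which establishes the conjectured deformation theory.

\begin{theorem*}
Let $(X,\Phi)$ be a $\Spin(7)$-conifold whose singularities have links $(\Sigma_i,\phi_i)$. Suppose that it has either no AC end, or one AC end with link $(\Sigma_\infty,\phi_\infty)$ and $b^3(\Sigma_\infty)=0$. Near $\Phi$, the moduli space of conifolds with the same asymptotic cones is the zero set of a smooth map between finite-dimensional spaces $H^1\to H^2$ (cf. Thm. \ref{kuranishi}). Moreover:
\begin{enumerate}[label=(\roman*)]
\item $\dim H^2\le\sum_i\big(\Ind(\phi_i)+\Null(\phi_i)\big)$.
\item The virtual dimension $\dim H^1-\dim H^2$ equals
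$$b^4_-(X)+n(X)+\Ind(\phi_\infty)-\sum_i\big(\Ind(\phi_i)+\Null(\phi_i)\big)+\sum_i\dim\aut(\phi_i)\;.$$
\end{enumerate}
\end{theorem*}

Here $b^4_-(X)$ is the negative index of the intersection form on $H^4_c(X)$. If there is an AC end, then $n(X)=0$. Otherwise $n(X)$ is the dimension of the space of parallel sections of $\Lambda^4_1\oplus\Lambda^4_7$, and the term $\Ind(\phi_\infty)$ is omitted.

The last sum only records how each tangent cone is identified with its model. If we discard it, then for $X=\R\times\Sigma$ with an infinitesimally rigid singularity the virtual dimension is the difference of the two indices.

Conical singularities of exceptional holonomy are known on spaces whose end is asymptotic to a circle bundle over a cone. See Foscolo, Haskins and Nordström \cite{FHN21} for $G_2$ and Lehmann \cite{Leh22} for $\Spin(7)$. Those metrics have cohomogeneity one. Ours do not, as $\phi_*$ is inhomogeneous. An earlier inhomogeneous nearly parallel structure, on the Berger space, is due to Salamon and Singhal \cite{SS26}. In the Calabi--Yau setting, conifolds with both kinds of end arise from partial resolutions, see for instance \cite{CGT22}.

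Our starting point is the squashed structure on $N(1,1)$. It has an $8$-dimensional space of infinitesimal deformations, by Alexandrov and Semmelmann \cite{AS12}. All of them are obstructed at second order, by Nagy and Semmelmann \cite{NS21} (cf. \cite{DS20}). We treat $k/l$ as a real parameter, and show that this degenerate critical point splits when the parameter leaves $1$. The trajectory between the resulting critical points is found with Mielke's centre manifold theorem for elliptic equations \cite{Mie88}. The mechanism is that of Zamolodchikov's renormalisation group flows between nearby fixed points \cite{Zam87}. The deformation theory follows the general plan of \cite{Nor08,KL20,Leh24}.

\section{$\Spin(7)$-cones}

We first collect some standard facts, for which we refer to \cite[Ch. 10]{Joy00}. A $4$-form is admissible if it defines a $\Spin(7)$-structure, and the structure is torsion-free exactly when the form is closed. A torsion-free $\Phi$ gives parallel splittings
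$$\Lambda^3=\Lambda^3_8\oplus\Lambda^3_{48}\;,\qquad\Lambda^4=\Lambda^4_+\oplus\Lambda^4_-\;,\qquad \Lambda^4_+=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27}\;,$$
where $\Lambda^3_8=\{V\lrcorner\Phi\}$. The admissible forms make up a submanifold of $\Lambda^4$, with tangent space $\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_-$ at $\Phi$. The Hodge Laplacian preserves the splittings, and equals $\nabla^*\nabla$ on $\Lambda^1$, $\Lambda^3_8$, $\Lambda^4_1$ and $\Lambda^4_7$.

For a vector field $V$, put
$$LV=\lie_V\Phi\;,\qquad DV=(LV)^+\in\Omega^4_1\oplus\Omega^4_7\;.$$
The two components of $DV$ are multiples of $\operatorname{div}V$ and $\pi_7dV^\flat$. After rescaling them, $D$ is the Dirac operator. In particular, its kernel consists of harmonic fields, and it maps harmonic fields to harmonic forms.

\subsection{Homogeneous forms}
Let $(\Sigma,\phi)$ be closed, connected and nearly parallel. We always assume that $\Sigma$ is not the round sphere, so its cone has no parallel vector field. Write $r=e^t$ and $E=r\partial_r=\partial_t$. A tensor $u$ is homogeneous of \emph{rate} $\nu$ if $\nabla_Eu=\nu u$. If also $\nabla^*\nabla u=0$, then integration over the link gives
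\begin{equation}\label{bochner}
\nu(\nu+6)\|u\|^2_{L^2(\Sigma)}=\|\nabla^{\mathrm{tan}}u\|^2_{L^2(\Sigma)}\;.
\end{equation}
Denote by $\cH(\nu)$ the space of harmonic vector fields of rate $\nu$, and by $\cD(\nu)\subseteq\cH(\nu)$ the kernel of $D$. Both are eigenspaces of self-adjoint elliptic operators on $\Sigma$.

\begin{lemma}\label{dirac}
\begin{enumerate}[label=(\roman*)]
\item We have $\cD(\nu)=0$ for $\nu\in(-7,0]$. The adjoint $D^*$ has no homogeneous solutions with rate in $(-7,0)$.
\item For $\nu\in(0,1)$, the space $\cD(\nu)$ consists of the fields $\nabla(r^{\nu+1}f)$ with $\Delta f=(\nu+1)(\nu+7)f$. The space $\cD(1)$ is the sum of $\aut(\phi)$ and the fields $\nabla(r^2f)$ with $\Delta f=16f$.
\item The kernel of $L$ on $\cD(\nu)$ is zero for $\nu\in(0,1)$, and is $\aut(\phi)$ for $\nu=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{bochner}, there are no harmonic fields with rate in $[-6,0]$, and no harmonic sections of $\Lambda^4_1\oplus\Lambda^4_7$ with rate in $(-6,0)$. The solutions of $D$ of rate $\nu$ are dual to those of $D^*$ of rate $-7-\nu$. This proves (i).

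Let $V\in\cD(\nu)$ with $0<\nu\le1$. The form $dV^\flat$ is closed and coclosed, so $E\lrcorner dV^\flat=(\nu+1)r^{\nu+1}a$ is coclosed and harmonic. Thus $a$ is a coclosed $1$-form on $\Sigma$ with $\Delta a=(\nu+1)(\nu+5)a$. Since $\operatorname{Ric}=6g$, either $a=0$, or $\nu=1$ and $a$ is Killing.

The form $V^\flat-r^{\nu+1}a$ is closed and coclosed, so it is the differential of a harmonic function of degree $\nu+1$. Gradients of harmonic functions lie in $\ker D$. Hence so does the Killing field, which therefore preserves $\Phi_C$. This proves (ii). Part (iii) follows, because a gradient Killing field is parallel.
\end{proof}

A $4$-form $e^{4t}(dt\wedge\gamma+\beta)$ on the cone is closed if and only if
\begin{equation}\label{closed}
d\beta=0\;,\qquad\partial_t\beta+4\beta=d\gamma\;.
\end{equation}
It is anti-self-dual if and only if $\gamma=-*\beta$. So the space $\cK(\lambda)$ of closed anti-self-dual forms of rate $\lambda$ is identified with the $\lambda$-eigenspace of the self-adjoint operator
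$$A=-d*-\,4$$
on closed $4$-forms on $\Sigma$. In particular, $\cE(-\lambda-4)\subseteq\cK(\lambda)$ for $\lambda\neq-4$.

\begin{lemma}\label{asd}
Let $\lambda>-4$. If $\cH(\lambda+1)=0$, then $\cK(\lambda)=\cE(-\lambda-4)$. If $\lambda\le0$, then
$$\cK(\lambda)=\cE(-\lambda-4)\oplus L\,\cD(\lambda+1)\;.$$
If $\phi$ is proper, then $\cH(1)=\cD(1)\oplus\R E$.
\end{lemma}
\begin{proof}
Let $\chi\in\cK(\lambda)$ have tangential part $\beta$. The $3$-form $E\lrcorner\chi=-r^{\lambda+4}*\beta$ is coclosed, because $\chi$ is coclosed and $E^\flat$ is closed. Its differential is $(\lambda+4)\chi$, so it is harmonic. Hence its $\Lambda^3_8$ component is $V_\chi\lrcorner\Phi_C$ with $V_\chi\in\cH(\lambda+1)$.

The forms $(V\lrcorner\Phi_C)|_\Sigma$ span $\Lambda^3_1\oplus\Lambda^3_7$ at each point. Thus $V_\chi=0$ exactly when $\beta\in\Omega^4_{27}$. This proves the first claim.

Now let $\lambda\le0$ and $V\in\cH(\lambda+1)$. By \eqref{bochner}, $DV$ vanishes if $\lambda<0$, and is parallel if $\lambda=0$. Every parallel section of $\Lambda^4_1\oplus\Lambda^4_7$ equals $L(cE+IE)$, where $c\in\R$ and $I$ is a parallel section of $\Lambda^2_7$. So $\cH(\lambda+1)$ is spanned by $\cD(\lambda+1)$ and, if $\lambda=0$, these fields $cE+IE$. For proper $\phi$ we have $I=0$, which gives the last claim.

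Since $d^*\beta=-(\lambda+4)*\beta$, integration by parts gives
$$\int_\Sigma\langle\beta,LV|_\Sigma\rangle=(\lambda+4)\int_\Sigma\langle V_\chi\lrcorner\Phi_C,V\lrcorner\Phi_C\rangle\;.$$
The left side vanishes for $V=cE+IE$, because $LV|_\Sigma$ is then an eigenform of $d*$ with eigenvalue $+4$. Therefore $\chi$ is orthogonal to $L\,\cD(\lambda+1)$ if and only if $V_\chi=0$.
\end{proof}

Counting eigenvalues with multiplicity, Lemmas \ref{dirac} and \ref{asd} give
\begin{equation}\label{count}
\Ind(\phi)=\#\big(\operatorname{Spec}A\cap(-4,0)\big)-\#\big(\operatorname{Spec}\Delta|_{\Omega^0}\cap(7,16)\big)\;.
\end{equation}

\subsection{An elliptic version of Hitchin's flow}
Hitchin's flow is the equation $d\Phi=0$ written in geodesic coordinates. We use a different gauge.

Consider the admissible forms $dt\wedge(\phi+\gamma)+\psi+\beta$ near $dt\wedge\phi+\psi$ for which $dt\wedge\gamma+\beta$ has no component in $\Lambda^4_1\oplus\Lambda^4_7$. They form a submanifold tangent to $\Lambda^4_-$. It is therefore a graph
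$$\gamma=-*\beta+q(\beta)\;,\qquad q(\beta)=q_2(\beta)+O(|\beta|^3)\;,$$
where $q$ is smooth and $G_2$-equivariant, and $q_2$ is quadratic. By \eqref{closed}, every small family $\beta(t)$ of closed $4$-forms with
\begin{equation}\label{flow}
\partial_t\beta=A\beta+d\,q(\beta)
\end{equation}
defines a torsion-free $\Spin(7)$-structure
\begin{equation}\label{Phi}
\Phi=e^{4t}\Big(dt\wedge\big(\phi-*\beta+q(\beta)\big)+\psi+\beta\Big)\;.
\end{equation}
The symbol of $d$ is injective on $\Lambda^4_-$. So small solutions, and their differences, satisfy interior elliptic estimates on $\R\times\Sigma$.

\begin{lemma}\label{cubic}
For $\beta\in\Lambda^4_{27}$, let $\ddot\phi(\beta)$ be the second derivative at $\epsilon=0$ of the $3$-form $\phi_\epsilon$ dual to $\psi+\epsilon\beta$. Then $\pi_{27}\,\ddot\phi(\beta)=2\pi_{27}\,q_2(\beta)$.
\end{lemma}
\begin{proof}
The curves $dt\wedge\phi_\epsilon+\psi+\epsilon\beta$ and $dt\wedge(\phi-\epsilon*\beta+q(\epsilon\beta))+\psi+\epsilon\beta$ are admissible and have the same velocity. So the difference $dt\wedge(\ddot\phi-2q_2)$ of their accelerations is tangent to the admissible forms. It is then orthogonal to the $27$-dimensional summand of $\Lambda^4_+$, which is $\{dt\wedge a+*a\mid a\in\Lambda^3_{27}\}$.
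\end{proof}

\section{Deformations of $\Spin(7)$-conifolds}

\begin{definition}
A $\Spin(7)$-conifold is a connected $8$-manifold $X$ with a torsion-free $\Spin(7)$-structure $\Phi$ and a finite, non-empty set of ends, each of which is CS or AC. A CS end is identified with $\{r<1\}$ in a cone, and an AC end with $\{r>1\}$, so that
$$|\nabla^j(\Phi-\Phi_C)|=O(r^{\nu-j})\quad\text{for all }j\;.$$
Here $\nu>0$ on a CS end and $\nu<0$ on an AC end.
\end{definition}

We assume that there is at most one AC end, and that its link has $b^3=0$. Objects attached to the CS ends carry a subscript $i$, and those attached to the AC end a subscript $\infty$.

Let $W^m_{(w_0,w_\infty)}$ be the Sobolev space with squared norm $\sum_{j\le m}\int|r^{j-w}\nabla^ju|^2r^{-8}$, where $w=w_0$ on the CS ends and $w=w_\infty$ on the AC end. The weight $-4$ corresponds to $L^2$. A weight is \emph{critical} for an operator if it is the rate of a homogeneous solution on the relevant cone.

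We use the following consequences of the theory of Lockhart and McOwen \cite{LM85}, for $T=d+d^*$, $D$ or $D^*$. No logarithms occur, since the corresponding operators on the links are self-adjoint.
\begin{enumerate}[label=(\alph*)]
\item At non-critical weights $T$ is Fredholm, and $\|u\|\le C(\|Tu\|+\|u\|_{L^2(X_0)})$ for a compact set $X_0$. Raising $w_0$ past a critical rate lowers the index by the dimension of the space of homogeneous solutions. Raising $w_\infty$ raises the index in the same way.
\item Suppose that on some end $u$ has weight $w$, and $Tu$ has a better weight $w'-1$, with $w'$ non-critical. Then either $u$ has weight $w'$ there, or $u$ has a \emph{leading term}. This is a non-zero homogeneous solution $u_0$, with rate between $w$ and $w'$, such that $u-u_0$ is of strictly smaller order.
\end{enumerate}

Fix $m\geq8$ and a sufficiently small $\delta>0$, and put $W=W^m_{(\delta,-\delta)}$. Let $\BB\subset W$ be the space of closed $4$-forms, and let $\VV$ be the space of vector fields in $W^{m+1}_{(1+\delta,1-\delta)}$.

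\begin{theorem}\label{kuranishi}
There are finite-dimensional spaces $H^1$ and $H^2$, a neighbourhood $U$ of $0\in H^1$, and a smooth map $\Ob\colon U\to H^2$ with $\Ob(0)=0$ and $d_0\Ob=0$, satisfying the following.
\begin{enumerate}[label=(\roman*)]
\item The points $x\in\Ob^{-1}(0)$ parametrise smooth torsion-free structures $\Phi_x\in\Phi+\BB$.
\item Every torsion-free $\Phi'$ with $\Phi'-\Phi$ small in $W^{m+2}_{(\delta,-\delta)}$ is pulled back to exactly one $\Phi_x$ by a diffeomorphism $\exp V$ with $V\in\VV$ small.
\item We have $\dim H^2\le\sum_i\big(\Ind(\phi_i)+\Null(\phi_i)\big)$, and $\dim H^1-\dim H^2$ equals
$$b^4_-(X)+n(X)+\Ind(\phi_\infty)-\sum_i\big(\Ind(\phi_i)+\Null(\phi_i)-\dim\aut(\phi_i)\big)\;.$$
\end{enumerate}
\end{theorem}

The proof compares the two operators
$$P\colon\BB\to W(\Lambda^4_+)\;,\quad P\alpha=\alpha^+\;,\qquad\text{and}\qquad D=PL\colon\VV\to W(\Lambda^4_1\oplus\Lambda^4_7)\;.$$
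For a small $\epsilon>0$, let $\BB'\supseteq\BB$ be the space of closed forms in $W^m_{(-4+\epsilon,-\delta)}$ with $\alpha^+\in W$. Let $\VV'\supseteq\VV$ be the space of fields in $W^{m+1}_{(-3+\epsilon,1-\delta)}$ with $DV\in W$. Put
\begin{align*}
k_0&=\sum_i\sum_{-4<\lambda\le0}\dim\cK_i(\lambda)\;,& k_\infty&=\sum_{-4<\lambda<0}\dim\cK_\infty(\lambda)\;,\\
d_0&=\sum_i\sum_{0<\nu\le1}\dim\cD_i(\nu)\;,& d_\infty&=\sum_{0<\nu<1}\dim\cD_\infty(\nu)\;.
\end{align*}
By Lemmas \ref{dirac} and \ref{asd},
\begin{equation}\label{kd}
k_\infty-d_\infty=\Ind(\phi_\infty)\;,\qquad k_0-d_0=\sum_i\big(\Ind(\phi_i)+\Null(\phi_i)-\dim\aut(\phi_i)\big)\;.
\end{equation}

\begin{lemma}\label{Plemma}
The operator $P$ is Fredholm, of index $b^4_-(X)+k_\infty-k_0$. Moreover, $P(\BB')=W(\Lambda^4_+)$ and $\dim\BB'/\BB=k_0$.
\end{lemma}
\begin{proof}
If $\alpha$ is closed, then $d\alpha^-=-d\alpha^+$, and $d^*\alpha^-$ is determined by $d\alpha^-$. So (a) gives
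$$\|\alpha\|\le C\big(\|\alpha^+\|+\|\alpha\|_{L^2(X_0)}\big)\;.$$
Thus $P$ has closed range and finite-dimensional kernel. The same holds for the analogous operator $\widehat P$ at the weights $(-4+\epsilon,-\delta)$. The argument works for every metric with the given asymptotics. So both indices are unchanged if we deform the metric to one that is exactly conical on the ends.

We claim that $\widehat P$ is onto for all these metrics. Let $\sigma$ be self-dual and compactly supported. Take its $L^2$ decomposition $\sigma=\sigma_1+\sigma_2+\sigma_3$, where $\sigma_1\in\overline{dC_c^\infty}$, $\sigma_2\in\overline{d^*C_c^\infty}$, and $\sigma_3$ is closed and coclosed. Then $*\sigma_1=\sigma_2$ and $*\sigma_3=\sigma_3$. So
\begin{equation}\label{L2}
\alpha=2\sigma_1+\sigma_3
\end{equation}
is closed and square integrable, and $\alpha^+=\sigma$. A leading term of $\alpha$ on a CS end is square integrable, so it has rate greater than $-4$. By (b), $\alpha$ lies in the domain of $\widehat P$. The range is therefore dense as well as closed, which proves the claim.

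It follows that $P(\BB')=W(\Lambda^4_+)$ and $\dim\BB'/\BB=\ind\widehat P-\ind P$. We may now assume that the ends are exactly conical.

By (b), a form in $\BB'$ differs on each CS end from a form of weight $\delta$ by a unique sum of elements of the spaces $\cK_i(\lambda)$, $-4<\lambda\le0$. Each such element is exact, and cutting off a primitive extends it to $\BB'$. Hence $\dim\BB'/\BB=k_0$.

Similarly, on the AC end, a form in $\ker\widehat P$ is the sum of an $L^2$ form and elements of the spaces $\cK_\infty(\lambda)$, $-4<\lambda<0$. The rate $-4$ does not occur, because $b^4(\Sigma_\infty)=b^3(\Sigma_\infty)=0$. Every such element is realised, by cutting off a primitive and correcting with \eqref{L2}.

Finally, the space of closed anti-self-dual $L^2$ forms is conformally invariant, so it can be computed with cylindrical ends. It has dimension $b^4_-(X)$ by \cite[Prop. 4.9]{APS75}. Thus $\ind\widehat P=b^4_-(X)+k_\infty$.
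\end{proof}

\begin{lemma}\label{Dlemma}
The operator $D$ on $\VV$ has index $-n(X)+d_\infty-d_0$, and $\dim\VV'/\VV=d_0$. A field with $LV=0$, which is $O(r)$ on the CS ends and has weight $1-\delta$ on the AC end, vanishes. In particular, $L$ is injective on $\VV$.
\end{lemma}
\begin{proof}
Take first a weight in $(-7,0)$ on every end. By Lemma \ref{dirac}(i) and (b), elements of the kernel and of the cokernel have every weight in this interval. We may then integrate $\langle\nabla^*\nabla u,u\rangle=0$ by parts, so they are parallel. There are no parallel vector fields, and a parallel form cannot decay on an AC end. The index at this weight is therefore $-n(X)$. The first two claims now follow from (a).

Let $V$ be as in the last claim. A leading term on the AC end would preserve $\Phi_C$, which Lemma \ref{dirac} excludes. So $V$ has every weight greater than $-7$ there. Integration by parts again shows that $V$ is parallel, hence zero.
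\end{proof}

\begin{proof}[Proof of Theorem \ref{kuranishi}]
Choose a complement $F_0$ to the image of $D$, consisting of smooth compactly supported sections. Put $S_0=\{\alpha\in\BB\mid\pi_{1\oplus7}\alpha\in F_0\}$. Then $\BB=L\VV+S_0$ and $L\VV\cap S_0=L(\ker D)$. Let $S$ be a closed complement to $L(\ker D)$ in $S_0$, so that $\BB=L\VV\oplus S$.

The image of $P$ contains that of $D$. Hence $P\colon S_0\to F_0\oplus W(\Lambda^4_{27})$ has the same index as $P$. It follows that $\pi_{27}\colon S\to W(\Lambda^4_{27})$ is Fredholm, of index
$$\ind P+\dim F_0-\dim\ker D=\ind P-\ind D\;.$$
Let $H^1$ and $H^2$ be its kernel and cokernel. The formula for $\dim H^1-\dim H^2$ follows from Lemmas \ref{Plemma} and \ref{Dlemma} and \eqref{kd}.

For small $\alpha$, the form $\Phi+\alpha$ is admissible if and only if $\pi_{27}\alpha=Q(\alpha-\pi_{27}\alpha)$. Here $Q$ is a smooth fibrewise map vanishing to second order. Since $W$ is closed under multiplication, this equation defines a smooth Fredholm map on a neighbourhood of $0\in S$. Its Lyapunov--Schmidt reduction is $\Ob$. The solutions are smooth by elliptic regularity, which proves (i).

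The map $(V,\Phi')\mapsto(\exp V)^*\Phi'-\Phi\in\BB$ is of class $C^1$ in the stated norms. Its derivative in $V$ at $(0,\Phi)$ is $L$, which is injective with image complementary to $S$. The implicit function theorem gives (ii).

It remains to bound $H^2$. As $\pi_{27}L=0$, the space $H^2$ is the cokernel of $\pi_{27}$ on all of $\BB$. The map $\pi_{27}$ sends $\BB'$ onto $W(\Lambda^4_{27})$ and kills $L\VV'\subseteq\BB'$. Therefore
$$\dim H^2\le\dim\BB'/(\BB+L\VV')\;.$$
Suppose that $V\in\VV'$ and $LV\in\BB$. A leading term of $V$ on a CS end preserves $\Phi_C$, so it lies in $\aut(\phi_i)$ by Lemma \ref{dirac}. If there is none on any CS end, then $V\in\VV$. Hence the kernel of $\VV'/\VV\to\BB'/\BB$ has dimension at most $\sum_i\dim\aut(\phi_i)$. We obtain
$$\dim H^2\le k_0-d_0+\sum_i\dim\aut(\phi_i)\;,$$
and \eqref{kd} finishes the proof.
\end{proof}

\section{The Aloff--Wallach spaces}\label{AW}

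\subsection{A circle of nearly parallel structures}
Throughout, $(a,b,c)$ is a cyclic permutation of $(1,2,3)$. Let $\theta_a$ be the $(b,c)$ entry of $g^{-1}dg$ on $\SU(3)$. The forms
$$\omega_a=\tfrac i2\theta_a\wedge\bar\theta_a\;,\qquad\Omega=\theta_1\wedge\theta_2\wedge\theta_3$$
descend to the flag manifold $\mathbb F=\SU(3)/T^2$. The Maurer--Cartan equation gives
$$d\omega_a=\Im\Omega\;,\qquad d\Re\Omega=4\sum_a\omega_b\wedge\omega_c\;.$$
For $\vartheta\in\R$, put
$$s_a=\tfrac13-\tfrac16\cos\big(\vartheta+\tfrac{2\pi a}3\big)\;,\qquad B=\sqrt{s_1s_2s_3}\;,\qquad e_a=B^{-1}s_a\big(4s_a-\tfrac32\big)\;.$$
Then $\sum s_a=1$, $\sum s_a^2=\frac38$ and $\sum e_a=0$. So $\sum e_a\omega_a$ is closed, and we can form the complex
$$\Omega_\vartheta=\Omega^*(\mathbb F)\oplus\eta\wedge\Omega^*(\mathbb F)\;,\qquad d\eta=\sum e_a\omega_a\;,$$
where $\eta$ is a formal generator of degree one. Consider the $G_2$-structure
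$$\phi_\vartheta=\eta\wedge\sum s_a\omega_a+B\Re\Omega\;,\qquad\psi_\vartheta=\sum s_bs_c\,\omega_b\wedge\omega_c-B\,\eta\wedge\Im\Omega\;.$$
Since $e_bs_c+e_cs_b+4B=s_bs_c/B$, it satisfies $d\phi_\vartheta=B^{-1}\psi_\vartheta$. Except in the proof of Proposition \ref{mu}, we rescale it so that $d\phi=4\psi$.

Suppose that $(e_1,e_2,e_3)$ is proportional to $(k,l,-k-l)$, with $k$ and $l$ coprime. We then call $\vartheta$ \emph{rational}. In this case $\eta$ is a multiple of a connection on the circle bundle $N(k,l)\to\mathbb F$, and $\Omega_\vartheta$ is the complex of $S^1$-invariant forms. The structure $\phi_{k,l}:=\phi_\vartheta$ is one of the known homogeneous nearly parallel structures \cite{CR84,FKMS97}.

At $\vartheta=0$ we have $s=(\frac5{12},\frac5{12},\frac16)$, which is the squashed $3$-Sasaki structure on $N(1,1)$. Because
$$e_1-e_2=B^{-1}(s_1-s_2)\big(4s_1+4s_2-\tfrac32\big)\;,$$
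the ratio $e_1/e_2$ is a coordinate near $\vartheta=0$. So every $k/l$ close to $1$ comes from a small rational $\vartheta$.

The advantage of $\Omega_\vartheta$ is that invariant objects are sections of fixed bundles over $\mathbb F$. The operators acting on them are elliptic on $\mathbb F$ and depend smoothly on $\vartheta$. All norms of invariant objects are taken on $\mathbb F$, and $o(1)$ refers to $\vartheta\to0$. Non-invariant objects are controlled by the next lemma.

\begin{lemma}\label{collapse}
Fix $\Lambda>0$, and let $\vartheta\neq0$ be rational and sufficiently small. Let $\phi$ be an $S^1$-invariant nearly parallel structure on $N(k,l)$ that is $C^3$-close to $\phi_\vartheta$. Then all its Killing spinors, and all eigenforms of its Laplacian with eigenvalue at most $\Lambda$, are $S^1$-invariant.
\end{lemma}
\begin{proof}
Let $\xi$ generate the circle action, with $\eta(\xi)=1$. The curvature and $\nabla\xi$ are bounded independently of $\vartheta$. By the Bochner formula, the sections in question satisfy $\|\lie_\xi u\|\le C\|u\|$ in $L^2$.

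The Euler class is a fixed multiple of $(k,l,-k-l)$, while $d\eta$ stays bounded. So the period of $\xi$ is $O(1/k)$, and $k\to\infty$ as $\vartheta\to0$. On a non-trivial Fourier mode, $\|\lie_\xi u\|\geq C^{-1}k\|u\|$. Such modes must therefore vanish.
\end{proof}

\begin{proposition}\label{N11}
The structure $\phi_0$ on $N(1,1)$ satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item It is proper, and $\aut(\phi_0)=\su(3)\oplus\su(2)$.
\item The space $\cE(-4)$ is the adjoint representation of $\SU(3)$. For every non-zero $\beta\in\cE(-4)$, the linear form $\beta'\mapsto\int\ddot\phi(\beta)\wedge\beta'$ on $\cE(-4)$ is non-zero.
\item $\Ind(\phi_0)=1$, and the corresponding eigenform is $S^1$-invariant.
\item The eigenvalues of $\Delta$ on $S^1$-invariant functions are $0$, $\frac{40}3$, and values at least $\frac{80}3$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), see \cite{FKMS97} and \cite{Sha01}. Part (ii) is proved in \cite{AS12} and \cite[Thms. 1.1 and 1.2]{NS21}.

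By \cite{NS23}, the Einstein co-index is $1$, and by \cite{Sol24} it is an upper bound for the Hitchin index. On the other hand, the structure equations show that the Hodge dual of $\phi_0-7s_3\,\eta\wedge\omega_3$, suitably rescaled, lies in $\cE(-\frac23)$. This proves (iii).

After rescaling, the metric on $\mathbb F$ is $\frac9{10}(|\theta_1|^2+|\theta_2|^2)+\frac9{25}|\theta_3|^2$. Its Laplacian is $\frac{10}9C+\frac53C_3$, where $C$ and $C_3$ are the Casimir operators of $\SU(3)$ and of the subgroup $\SU(2)$ containing the direction $\theta_3$. On $C^\infty(\mathbb F)$, the operator $C$ takes the values $0$, $12$, and values at least $24$. The operator $C_3$ takes the value $0$ and values at least $8$. This gives (iv).
\end{proof}

The factor $\su(2)$ commutes with $\SU(3)$, so it acts trivially on $\cE(-4)$. By Lemmas \ref{dirac} and \ref{asd}, the $S^1$-invariant parts at $\vartheta=0$ are therefore
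\begin{equation}\label{kernels}
\ker A=\cE(-4)\cong\su(3)\;,\qquad\cD(1)=\su(3)\oplus\uu(1)\;,\qquad\cH(1)=\cD(1)\oplus\R E\;.
\end{equation}
For small $\vartheta$, the kernel of $A$ continues to an $8$-dimensional eigenspace in $\Omega_\vartheta$. By $\SU(3)$-symmetry it has a single eigenvalue $\mu(\vartheta)$, with $\mu(0)=0$.

The ten fields spanning $\cH(1)$ remain harmonic of rate $1$, and by continuity there are no other invariant harmonic fields of rate close to $1$. By the proof of Lemma \ref{asd}, the eigenspace is of type $27$ for rational $\vartheta$. Indeed, $V_\chi$ vanishes if $\mu\neq0$, and if $\mu=0$ the lemma applies with $L\,\cD(1)=0$.

Let $K=\U(2)\rtimes\Z_2$. Here $\U(2)$ is the centraliser of $\zeta=i\operatorname{diag}(1,1,-2)$, acting on the left, and $\Z_2$ acts by $g\mapsto\bar g$ and $\eta\mapsto-\eta$. This group preserves $\phi_\vartheta$. It fixes no non-zero element of $\su(3)\oplus\uu(1)$.

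Let $\beta_\vartheta$ be a unit eigenform spanning the $\U(2)$-fixed line in the $\mu(\vartheta)$-eigenspace, chosen to depend smoothly on $\vartheta$. The linear form of Proposition \ref{N11}(ii) for $\beta=\beta_0$ is $\U(2)$-invariant, so
\begin{equation}\label{obstructed}
\int\ddot\phi(\beta_0)\wedge\beta_0\neq0\;.
\end{equation}
This expression is cubic in $\beta_0$ and invariant under $\Z_2$. Hence $\beta_0$, and with it $\beta_\vartheta$, is fixed by all of $K$.

\subsection{The small eigenvalue}
Interchanging $k$ and $l$ shows that $\mu$ is even in $\vartheta$, so first order perturbation theory says nothing about it. We determine its sign by reducing the linearised equation to a $3\times3$ matrix.

\begin{proposition}\label{mu}
For small rational $\vartheta\neq0$, we have $\mu(\vartheta)>0$.
\end{proposition}
\begin{proof}
We use the normalisation $d\phi=B^{-1}\psi$. Let $J=*(\frac43\pi_1+\pi_7-\pi_{27})$ be the linearisation of $\phi\mapsto\psi$, and put
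$$\mathcal J=d-B^{-1}J\;,\qquad\mathfrak b(\gamma_1,\gamma_2)=\int\gamma_1\wedge\mathcal J\gamma_2\;.$$
The form $\mathfrak b$ is symmetric, and $\mathcal J$ kills every Lie derivative of $\phi$. The $3$-form $\gamma_\vartheta=-*\beta_\vartheta$ satisfies
\begin{equation}\label{eigen}
\mathcal J\gamma_\vartheta=-\frac{\mu}{4B}*\gamma_\vartheta\;.
\end{equation}

\emph{Step 1: the forms.} Write the diagonal entries of $g^{-1}\zeta g$ as $ix_a$, and its $(b,c)$ entry as $y_a$. Put
$$u_a=x_b-x_c\;,\qquad R_a+iI_a=\bar y_a\theta_a\;,\qquad P_a=\Re(y_a\theta_b\wedge\theta_c)\;.$$
From $d(g^{-1}\zeta g)=[g^{-1}\zeta g,g^{-1}dg]$ we get
$$du_a=4I_a-2I_b-2I_c\;,\qquad dR_a=2u_a\omega_a+P_a-P_b-P_c\;.$$
A linear combination $p$ of the $x_a$ is determined by the numbers $p^a$ in $dp=\sum p^aI_a$. They are arbitrary, subject to $\sum p^a=0$.

Comparing the weights of $T^2$ on $\su(3)$ and on $\Lambda^3\R^7$ gives all $K$-invariant $3$-forms in the adjoint isotypic component. They are
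\begin{equation}\label{ansatz}
\gamma=\eta\wedge\sum s_ap_a\omega_a+Bp_0\Re\Omega+B\sum\big(m_{ab}R_a\wedge\omega_b+m_{ac}R_a\wedge\omega_c\big)+\eta\wedge\sum n_aP_a\;,
\end{equation}
where $p_0,\dots,p_3$ are linear combinations of the $x_a$, and the $m$'s and $n$'s are constants.

Let $V$ be the vector field with $\eta(V)=0$ and $\theta_a(V)=-iv_ay_a$, for constants $v_a$. Then $\lie_V\phi=d(V\lrcorner\phi)+B^{-1}V\lrcorner\psi$ is of the form \eqref{ansatz}, with
$$n_a=(2s_a-1)v_a-(s_1v_1+s_2v_2+s_3v_3)\;.$$
This linear map is invertible, because all $s_a<\frac12$. So there is a unique such $V$ for which $\gamma'_\vartheta=\gamma_\vartheta+\lie_V\phi$ has $n=0$.

\emph{Step 2: the operator.} Let $\gamma$ be as in \eqref{ansatz}, with $n=0$. Put
\begin{gather*}
\varepsilon=\tfrac13(p_1+p_2+p_3-2p_0)\;,\qquad \widetilde w_a=\tfrac12\Big(\frac{m_{ab}}{s_b}-\frac{m_{ac}}{s_c}\Big)\;,\\
\Theta_a=\big(4s_c-\tfrac52\big)p_b+\big(4s_b-\tfrac52\big)p_c+2\varepsilon+4s_ap_0\;.
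\end{gather*}
The first two terms of $\gamma$ are the variation of $\phi$ when $\eta$ is scaled by $1+\varepsilon$ and $\theta_a$ by $1+\frac12(p_a-\varepsilon)$. This determines $J$ on them.

For the third term, use an orthonormal coframe. The form $R_a\wedge(\omega_b+\omega_c)-\eta\wedge P_a$ then lies in $\Lambda^3_7$, and the other two combinations orthogonal to it lie in $\Lambda^3_{27}$. Moreover, $*(R_a\wedge\omega_b)=-\eta\wedge I_a\wedge\omega_c$. We find
\begin{equation}\label{Jgamma}
\begin{split}
\mathcal J\gamma={}&\Big(\varepsilon+p_0-\sum s_ap_a\Big)\,\eta\wedge\Im\Omega+B\sum\Big(\frac{\Theta_a}{s_a}+2m_{bc}u_b+2m_{cb}u_c\Big)\,\omega_b\wedge\omega_c\\
&+\sum\eta\wedge I_a\wedge\Big(s_b(\widetilde w_a-p_b^a)\,\omega_b-s_c(\widetilde w_a+p_c^a)\,\omega_c\Big)\;,
\end{split}
\end{equation}
modulo the forms $\omega_a\wedge P_a$. These wedge to zero with every form \eqref{ansatz} that has $n=0$.

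\emph{Step 3: elimination.} Given $w\in\R^3$, define $\gamma(w)$ by $n=0$ and
\begin{gather*}
p_b^a=-p_c^a=w_a\;,\qquad p_a^a=w_b-w_c\;,\qquad p_0=3\sum s_ap_a-\sum p_a\;,\\
m_{ab}=\frac{\Theta_c^c-\Theta_c^a}{12s_c}\;,\qquad m_{ac}=\frac{\Theta_b^b-\Theta_b^a}{12s_b}\;.
\end{gather*}
The last three formulae are exactly the conditions for the first line of \eqref{Jgamma} to vanish. So every solution of $\mathcal J\gamma=0$ with $n=0$ equals $\gamma(w)$ for some $w$, and has $\widetilde w=w$.

Substituting, we obtain
\begin{align*}
\Theta_a^a&=(12s_a-8)(s_b-s_c)\,w_a+(12s_a^2-8s_a+2)(w_b-w_c)\;,\\
\Theta_c^a-\Theta_b^a&=\big(8s_a-5-12(s_b-s_c)^2\big)w_a-(12s_a-8)(s_b-s_c)(w_b-w_c)\;.
\end{align*}
Using $s_bs_c=\frac5{16}-s_a+s_a^2$, this gives
$$24s_bs_c(w_a-\widetilde w_a)=(Hw)_a\;,$$
where $H$ is the symmetric matrix with entries
$$H_{aa}=72s_a^2-48s_a+5\;,\qquad H_{bc}=\tfrac52+4s_a-24s_a^2\;.$$
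We have $R_a\wedge I_a=|y_a|^2\omega_a$, and $\int|y_a|^2$ does not depend on $a$. So for every $\gamma'$ of the form \eqref{ansatz} with $n=0$,
\begin{equation}\label{pairing}
\mathfrak b\big(\gamma',\gamma(w)\big)=-C\,\big\langle Hw,\widetilde w(\gamma')\big\rangle\;,\qquad C=\frac B{12}\int|y_1|^2\,\eta\wedge\omega_1\wedge\omega_2\wedge\omega_3>0\;.
\end{equation}

\emph{Step 4: the sign.} At $\vartheta=0$,
$$H=\begin{pmatrix}-\frac52&\frac52&0\\[2pt] \frac52&-\frac52&0\\[2pt]0&0&-1\end{pmatrix}$$
has eigenvalues $0$, $-1$ and $-5$. The determinant of $H$ is a symmetric polynomial of degree at most $6$ in the $s_a$. Hence it is a polynomial of degree at most $2$ in $\cos3\vartheta$. Its values at $\vartheta=0,\frac\pi2,\pi$ are $0,\frac{46}{27},4$, so
$$\det H=\tfrac2{27}(1-\cos3\vartheta)(23-4\cos3\vartheta)\;.$$
Thus the eigenvalue $h(\vartheta)$ of $H$ that vanishes at $0$ is positive for small $\vartheta\neq0$.

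By Step 3, $\gamma_0'=\gamma(w_0)$ for some $w_0\in\ker H$. The form $\gamma_0$ is coclosed and of type $27$, so it is orthogonal to all Lie derivatives of $\phi$. Therefore $\langle\gamma(w_0),\gamma_0\rangle=\|\gamma_0\|^2$, and in particular $w_0\neq0$.

Continue $w_0$ to an eigenvector $w_\vartheta$ of $H$ with eigenvalue $h(\vartheta)$. Computing $\mathfrak b(\gamma'_\vartheta,\gamma(w_\vartheta))$ from \eqref{eigen} and from \eqref{pairing}, we get
$$\frac{\mu}{4B}\big(\|\gamma_0\|^2+o(1)\big)=C\,h\,\big(|w_0|^2+o(1)\big)\;.$$
So $\mu$ has the sign of $h$.
\end{proof}

\section{Connecting two cones}

From now on $\vartheta\neq0$ is small and rational, $M=N(k,l)$, and $\mu=\mu(\vartheta)>0$. Invariant Killing spinors solve an elliptic equation on $\mathbb F$, so the dimension of their space is upper semicontinuous. By Lemma \ref{collapse} and Proposition \ref{N11}(i), every invariant nearly parallel structure close to $\phi_\vartheta$ has only one Killing spinor. As $M$ is simply connected, all such structures are proper.

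\begin{proposition}\label{exist}
There is a $K\times S^1$-invariant $\Spin(7)$-conifold $(\R\times M,\Phi)$ with holonomy $\Spin(7)$. It is CS at $-\infty$, with link $\phi_{k,l}$. It is AC at $+\infty$, with a proper link $\phi_*$ on $M$ satisfying
\begin{equation}\label{psistar}
\psi_*=\psi_\vartheta+z_*\beta_\vartheta+O(z_*^2)\;,\qquad z_*=O(\mu)\;.
\end{equation}
\end{proposition}
\begin{proof}
\emph{The trajectory.} Fix $m\geq16$. Let $\mathsf H^m$ be the Sobolev space of closed $K$-invariant $4$-forms in $\Omega_0$. Since $b^4(N(1,1))=0$, the Laplacian on $4$-forms in $\Omega_\vartheta$ is invertible for all small real $\vartheta$. So the orthogonal projection onto closed forms depends smoothly on $\vartheta$, and identifies $\mathsf H^m$ with the corresponding space for $\Omega_\vartheta$. Equation \eqref{flow} becomes
$$\partial_t\beta=A_0\beta+\mathcal N(\beta,\vartheta)\;.$$
Here $A_0$ is self-adjoint on $\mathsf H^m$, with domain $\mathsf H^{m+1}$, compact resolvent and kernel $\R\beta_0$. The map $\mathcal N\colon\mathsf H^{m+1}\times\R\to\mathsf H^m$ is smooth near the origin, with $\mathcal N(0,\vartheta)=0$ and $\partial_\beta\mathcal N(0,0)=0$.

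Under these hypotheses, Mielke's theorem \cite{Mie88} (see also \cite[Ch. 2]{HI11}) gives a $C^4$ family of curves $z\mapsto\Xi(z,\vartheta)\in\mathsf H^{m+1}$ and a function $f(z,\vartheta)$ with two properties. First, $\Xi(0,\vartheta)=0$ and $\partial_z\Xi(0,0)=\beta_0$. Second, $\Xi(z(t),\vartheta)$ solves the equation whenever $z(t)$ is a small solution of $\dot z=f(z,\vartheta)$.

Differentiating this invariance once at $z=0$ shows, after rescaling $z$, that
$$\Xi=z\beta_\vartheta+O(z^2)\;,\qquad f=\mu(\vartheta)z+\kappa(\vartheta)z^2+O(z^3)\;.$$
Differentiating twice at $\vartheta=0$ and pairing with $\beta_0$ gives
$$\kappa(0)=\langle d\,q_2(\beta_0),\beta_0\rangle=-4\int q_2(\beta_0)\wedge\beta_0=-2\int\ddot\phi(\beta_0)\wedge\beta_0\;,$$
where we used Lemma \ref{cubic}. By \eqref{obstructed}, $\kappa(0)\neq0$.

Hence $f$ has a second zero $z_*=-\mu/\kappa+O(\mu^2)$, and
$$\partial_zf(z_*,\vartheta)=-\mu'\;,\qquad\mu'=\mu(1+o(1))>0\;.$$
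There is a solution $z(t)$ running from $0$ at $t=-\infty$ to $z_*$ at $t=+\infty$.

Let $\Phi$ be the structure \eqref{Phi} defined by $\Xi(z(t),\vartheta)$, and let $\Phi_*$ be the one defined by the constant solution $\Xi(z_*,\vartheta)$. Both are smooth and torsion-free. By elliptic estimates, $\Phi$ converges with all derivatives to the cone over $\phi_{k,l}$ at rate $\mu$ as $t\to-\infty$. It converges to $\Phi_*$ at rate $-\mu'$ as $t\to+\infty$.

\emph{The limit is a cone.} We have $\lie_{\partial_t}\Phi_*=4\Phi_*$. Thus $\lie_{\partial_t}g_*=2g_*$, $\operatorname{div}\partial_t=8$ and $\pi_7\,d(\partial_t^\flat)=0$.

Consider the operator $v\mapsto\operatorname{div}\nabla(e^{2t}v)$ on functions on $\mathbb F$. It is a small perturbation of $16-\Delta$ at $\vartheta=0$, which is invertible by Proposition \ref{N11}(iv). So there is a $K$-invariant function $u=e^{2t}v$ with $\operatorname{div}\nabla u=16$.

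The field $\partial_t-\frac12\nabla u$ lies in the kernel of $D$ for $\Phi_*$, and is invariant under $K\times S^1$ and translations. By \eqref{kernels} there is no such non-zero field at $\vartheta=z_*=0$. By ellipticity there is none nearby. Hence $\partial_t$ is a gradient, and $\nabla\partial_t=\operatorname{Id}$. So $\Phi_*$ is a cone, with Euler field $\partial_t$ and radius $|\partial_t|$.

Since $\beta_\vartheta$ is of type $27$, we have $|\partial_t|=e^t(1+O(z_*^2))$. The link $\{|\partial_t|=1\}$ is thus a graph over $M$, and restricting $\Phi_*$ to it gives \eqref{psistar}. As observed above, $\phi_*$ and $\phi_{k,l}$ are proper.

\emph{Holonomy.} The manifold $\R\times M$ is simply connected. If the holonomy of $\Phi$ were smaller than $\Spin(7)$, there would be a second parallel spinor. Rescaling at the singular point would give one on the cone over $\phi_{k,l}$, which is impossible.
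\end{proof}

\begin{proposition}\label{indices}
We have $\Ind(\phi_{k,l})=1$, $\Null(\phi_{k,l})=0$ and $\Ind(\phi_*)=2$. The automorphism algebras are
$$\aut(\phi_{k,l})=\su(3)\oplus\uu(1)\;,\qquad\aut(\phi_*)=\uu(2)\oplus\uu(1)\;.$$
\end{proposition}
\begin{proof}
By Lemma \ref{collapse}, we need only consider $S^1$-invariant objects, and these are governed by small perturbations of the operators for $\phi_0$. By Proposition \ref{N11}(iv), the second term of \eqref{count} does not change. No eigenvalue of $A$ crosses $-4$, since $b^4(N(1,1))=0$.

So in both cases the Hitchin index is $1$ plus the number of negative eigenvalues among the eight eigenvalues of $A$ near $0$. For $\phi_{k,l}$ all eight equal $\mu>0$. Together with \eqref{kernels}, this proves the claims about $\phi_{k,l}$.

For $\phi_*$ we apply first order perturbation theory at $\phi_{k,l}$, using \eqref{psistar}. The first order term is given by an $\SU(3)$-equivariant linear map $\su(3)\to\operatorname{Sym}^2\su(3)^*$. Such a map is unique up to scale, and sends $\zeta$ to a multiple of the quadratic form $w\mapsto i\operatorname{tr}(\zeta w^2)$.

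Under $\U(2)$ we have $\su(3)=\R\zeta\oplus\su(2)\oplus\C^2$. Up to $O(\mu^2)$, the eigenvalues of $A$ for $\phi_*$ on these three summands are therefore
\begin{equation}\label{three}
\mu-\tau\;,\qquad\mu+\tau\;,\qquad\mu-\tfrac12\tau\;,
\end{equation}
for a single number $\tau=O(\mu)$.

We determine $\tau$ from the first summand. The form $e^{-\mu't}\partial_z\Xi(z_*,\vartheta)$ solves the linearisation of \eqref{flow} at the constant solution. It defines a closed, $K$-invariant form $\alpha$ of rate $-\mu'$, tangent to the admissible forms at $\Phi_*$. On the link, $\alpha$ is $o(1)$-close to the anti-self-dual form defined by $\beta_0$, so its self-dual part is $o(1)$.

By \eqref{kernels}, $D$ is uniformly invertible on $K\times S^1$-invariant fields of rate close to $1$. Subtracting $LV$, for a field $V=o(1)$ of rate $1-\mu'$, turns $\alpha$ into a non-zero element of $\cK(-\mu')$. So the first eigenvalue is $-\mu'<0$. Hence $\tau=2\mu+o(\mu)$, and the second eigenvalue is $3\mu+o(\mu)>0$.

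The third eigenvalue is $o(\mu)$, and we show that it is not negative. By \eqref{kernels} and continuity, the spaces $\cD(\nu)$ for $\phi_*$ with $\nu$ close to $1$ add up to $\uu(2)\oplus\uu(1)\oplus\C^2$, as a representation of $\U(2)$. The first two summands are automorphisms. The summand $\C^2$ lies in a single $\cD(\nu)$. We have $\nu\geq1$, by Lemma \ref{dirac}(ii), because $\Delta$ has no eigenvalue near $16$.

Suppose that $L$ vanished on $\C^2$ for a sequence $\vartheta\to0$. Then $\aut(\phi_*)$ would converge to $\su(3)\oplus\uu(1)$. It preserves the line on which $A=-\mu'$. In the limit, $\su(3)$ would preserve a line in its adjoint representation, which is absurd.

So $L$ is injective on $\C^2$, which gives the claim about $\aut(\phi_*)$. Its image consists of closed anti-self-dual forms of rate $\nu-1\geq0$. Hence the third eigenvalue in \eqref{three} is $\nu-1$. Exactly one of the eight eigenvalues is negative, and $\Ind(\phi_*)=2$.
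\end{proof}

\begin{proposition}\label{regular}
For the conifold of Proposition \ref{exist}, $H^2=0$ and $\dim H^1=10$. Every torsion-free structure close to $\Phi$, in the sense of Theorem \ref{kuranishi}, is isomorphic to a rescaling of $\Phi$.
\end{proposition}
\begin{proof}
We show that $P$ is onto. Its range is closed, so it suffices to solve $\alpha^+=\sigma$ in $\BB$ for compactly supported $\sigma$.

Suppose first that $\sigma$ has zero average over $S^1$. Then so does the $L^2$ solution \eqref{L2}. By Lemma \ref{collapse}, the cone over $\phi_{k,l}$ has no non-invariant closed anti-self-dual forms with rate in $[-4,1]$. So $\alpha\in\BB$, by (b).

Now let $\sigma$ be invariant. Fix $w\in(-1,0)$ such that the invariant spectrum of $A$ for $\phi_0$ does not meet $[w,0)$. By Proposition \ref{mu}, the spectrum for $\phi_{k,l}$ does not meet $[w,\delta]$, provided $\delta<\mu$. Its distance from $w$ is bounded below independently of $\vartheta$.

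On the exact cone over $\phi_{k,l}$, prescribing $\alpha^+$ means prescribing $\sigma'=\gamma+*\beta$. Then \eqref{closed} reads $\partial_t\beta-A\beta=d\sigma'$. We solve this by Fourier transform in $t$ and expansion in eigenforms of $A$. This shows that $P$ is invertible on invariant forms with the weight $w$ at both ends, with a uniform bound.

The conformal class of $\Phi$ is uniformly $O(\mu)$-close to that of this cone, so the same holds for $\Phi$. The resulting solution has weight $w<-\delta$ at infinity. By (b), it has weight $\delta$ at the singular point. So again $\alpha\in\BB$.

Hence $P$ is onto and $H^2=0$. We have $H^4_c(\R\times M)=H^3(M)=0$. Theorem \ref{kuranishi} and Proposition \ref{indices} give $\dim H^1=2-1+9=10$.

We exhibit ten parameters. The first is the family $e^{-4\tau}T_\tau^*\Phi$, where $T_\tau$ is translation in $t$. The other nine come from pulling back by the flow of $\rho Z$, where $Z\in\aut(\phi_{k,l})$, and $\rho(t)$ equals $1$ near $-\infty$ and $0$ near $+\infty$. All these structures have the given asymptotics and are isomorphic to rescalings of $\Phi$.

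Suppose that a combination of their derivatives lies in $L\VV$. Then some field $Y=x\,\partial_t+\rho Z-V$, with $x\in\R$ and $V\in\VV$, satisfies $\lie_Y\Phi=4x\Phi$. This field is complete.

If $x\neq0$, the conifold is isometric to all its rescalings, and therefore to both of its cones. This is impossible, because the two links are proper and have automorphism algebras of different dimensions. So $x=0$. Then $Y=0$ by Lemma \ref{Dlemma}, and hence $Z=0$.

The family is thus an immersion into the $10$-dimensional manifold $\Ob^{-1}(0)$, and fills a neighbourhood of $\Phi$.
\end{proof}

\section{Outlook}

Our construction is perturbative, and it does not say how close to $1$ the ratio $k/l$ must be. The determinant in Proposition \ref{mu} vanishes only at the three copies of the squashed $N(1,1)$. It would be interesting to know whether $\phi_*$ and the trajectory persist for the other Aloff--Wallach spaces.

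Theorem \ref{kuranishi} applies to compact conifolds. It shows that their moduli spaces are smooth whenever all the links have $\Ind=\Null=0$. We do not construct compact examples whose cones have full holonomy. For those, the dimension formula predicts that a singularity modelled on $\phi_{k,l}$ costs one condition, and a singularity modelled on $\phi_*$ costs two, once its nullity is accounted for. The conifolds found here are the natural local models for the passage from the second to the first.

\end{document}
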